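\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathscr O}
\newcommand{\EE}{\mathscr E}
\newcommand{\VV}{\mathbb V}
\newcommand{\Hur}{\mathrm{Hur}^s}
\newcommand{\ram}{\operatorname{ram}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\var}{\operatorname{var}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\PGL}{\mathrm{PGL}}

\title{Parametrizing covers of degree at least six}
\author{Claude}
\date{Autonomous unpublished manuscript}

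\begin{document}

\begin{abstract}
For $d\geq 7$, we prove that every subvariety of codimension at most $\varepsilon_d g-1$ in the Hurwitz space of simply branched degree $d$, genus $g$ covers is of general type. Hence any rational parametrization of such covers misses a fixed proportion of the moduli. In degree $6$, we prove the same loss for parametrizations whose degree is bounded independently of the genus.
\end{abstract}
\maketitle

\section{Introduction}

Covers of degree at most $5$ can be written down using free parameters. We show that from degree $6$ on, no description of this kind exists, even if one is willing to discard most covers.

We work over $\mathbb C$. Let $\Hur_{d,g}$ be the space of simply branched degree $d$ covers of $\PP^1$ by smooth connected curves of genus $g$. Its dimension is the number of branch points, $n:=2g+2d-2$. Let $H_{d,g}:=\Hur_{d,g}/\PGL_2$ be the coarse quotient.

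\begin{theorem}[Theorem A]\label{t:A}
For each $d\geq 7$ there is $\varepsilon_d>0$ such that, for all $g$, every irreducible subvariety of $H_{d,g}$ of codimension at most $\varepsilon_d n-1$ is of general type. In particular, every unirational subvariety of $\Hur_{d,g}$ has dimension at most $(1-\varepsilon_d)n+1$.
\end{theorem}

A rational map $\PP^N\dashrightarrow \Hur_{d,g}$ has \emph{degree $m$} if its composition with the branch divisor map to $\PP^n$ is given by forms of degree $m$ without common factor. For $d=3,4,5$ the classical parametrizations are dominant and have degree at most $4,12,40$ in every genus. More generally, substituting polynomials into any fixed cover of affine space gives maps of bounded degree.

\begin{theorem}[Theorem B]\label{t:B}
There is $\varepsilon>0$ such that, for all $g$, the image of any rational map $\PP^N\dashrightarrow\Hur_{6,g}$ of degree $m\geq 1$ has dimension at most $(1-\varepsilon/m^2)n+1$.
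\end{theorem}

Both theorems follow from a single inequality, Theorem~\ref{t:main}.

\begin{remark}
Landesman, Vakil and Wood \cite[\S1]{LVW} ask whether covers of degree $6$ have a simple parametrization. Theorem~\ref{t:B} says they do not, when ``simple'' means of degree independent of $g$: a dominant parametrization has degree at least $\sqrt{\varepsilon n}$. They also ask whether $\Hur_{d,g}$ and the configuration space of $n$ points are piecewise isomorphic away from high codimension. Theorem~\ref{t:A} rules this out for $d\geq 7$. We do not address the unirationality of the individual spaces $H_{6,g}$, limits in the Grothendieck ring, or positive characteristic.
\end{remark}

\subsection{Motivation}

\subsubsection{Arithmetic motivation}
The counts of number fields of degree $d\leq5$ \cite{DH,B4,B5}, and their motivic analogues \cite{LVW}, rest on parametrizations. One might hope that in higher degree a partial parametrization still reaches a positive proportion of the fields of discriminant at most $X$, or at least $X^{1-o(1)}$ of them. In the function field dictionary $X=q^n$, so these hopes correspond to unirational subvarieties of codimension $O(1)$ and $o(n)$. Knowing the Kodaira dimension of $H_{d,g}$ would exclude neither. Theorem~\ref{t:A} excludes both, and shows that a power of $X$ is always lost.

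Linear codimension is the correct order. Curves of bidegree $(d,a)$ on $\PP^1\times\PP^1$ give unirational subvarieties of dimension $(\frac12+\frac1{d-1})n+O(1)$. They correspond to the lower bound $X^{1/2+1/(d-1)}$ of \cite{BSW}.

\subsubsection{Topological motivation}
Following \cite{EVW}, Landesman and Levy proved homological stability for Hurwitz spaces of every degree, and deduced a version of Bhargava's conjecture over $\mathbb F_q(t)$ for large $q$ prime to $d!$ \cite{LL1,LL2}. Thus stable homology does not distinguish $d\leq5$ from $d\geq6$. Our results show that the geometry changes drastically.

\subsubsection{Algebro-geometric motivation}
The spaces $H_{d,g}$ are unirational for $d\leq 5$ \cite{AC}, and for $d=6$ in most genera up to $45$ \cite{Geiss}. Farkas and Mullane \cite{FM} studied Kodaira dimensions when the branch points are ordered, and they survey the sporadic results in the unordered case.

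The closest precedents for Theorem~\ref{t:A} concern other moduli spaces. Weissauer \cite{Wei} showed that subvarieties of $\mathcal A_g$ of codimension at most $g-13$ are of general type. Farkas \cite{Far} showed that subvarieties of $\mathcal M_g$ of codimension less than $g/1250$ are not uniruled. For fixed $d$, the $d$-gonal locus has codimension about $g$, far outside that range.

\subsection{A question motivated by Theorem A}
Our constant $\varepsilon_d$ tends to $0$ as $d$ grows.

\begin{question}
Is the largest dimension of a unirational subvariety of $\Hur_{d,g}$ equal to $(\frac12+o(1))n$, as first $g$ and then $d$ tend to infinity?
\end{question}

\subsection{Idea of the proof}
Consider first a curve moving in all of $H_{d,g}$, along which branch points collide only in pairs. Let $N_1$, $N_3$ and $N_{22}$ count the collisions where the two transpositions are equal, overlapping and disjoint. Up to lower order terms, the canonical degree of the curve is $(N_3-N_1)/2$.

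An irreducible representation $\rho$ of $S_d$ gives a vector bundle on $\PP^1$ for each cover. If this bundle is nearly balanced, Bogomolov's inequality yields
\[
N_1+2\beta N_{22}\leq \tfrac{5-32\alpha}{9}\,N_3
\]
up to a small error, where $\alpha$ and $\beta$ are determined by the character of $\rho$. Averaging over two representations gives $N_1\leq N_3$ when $d=6$, and strictly more when $d\geq7$.

On a subvariety, three difficulties appear. The bundles become unbalanced, the normal bundle contributes to the canonical degree, and arbitrary collisions of branch points occur in codimension one. We bound the first two effects in terms of the codimension. We handle the third by a local inequality valid for every plane curve singularity.

Bogomolov expressions were used on Hurwitz spaces, for the Tschirnhausen and syzygy bundles, by Deopurkar and Patel \cite{Pat,DP}. The bundles attached to general $\rho$ appear in \cite{CVZ}. Lemma~\ref{l:gaps} adapts the isomonodromy arguments of \cite{BHH,LLitt}. Section~\ref{s:local} plays the role of the Reid--Tai analysis in \cite{HM,Far}.

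\subsection{Outline of the paper}
Section~\ref{s:setup} introduces test curves. Section~\ref{s:tangent} bounds the degree of the tangent sheaf along them, and Section~\ref{s:bog} proves the Bogomolov inequality we need. We compare the two bounds fiber by fiber in Section~\ref{s:local}, and conclude in Section~\ref{s:main}.

\subsection{Notation}
We fix $d\geq6$, so $n\geq 10$. Implied constants depend only on $d$. We write $a_+:=\max(a,0)$. A connected simply branched cover has monodromy group $S_d$.

\section{Background: test curves and their branch curves}\label{s:setup}

\begin{definition}
A \emph{family} is a smooth variety $W$ together with a morphism from a dense open $W^\circ$ to the stack $[\Hur_{d,g}/\PGL_2]$. Its \emph{codimension} $c$ is the codimension of the image in $H_{d,g}$. We set
\[
\eta:=\sqrt{(c+1)/n}.
\]
\end{definition}

A family gives a smooth conic bundle over $W^\circ$ with a cover. Let $\Xi\subset W\setminus W^\circ$ be a prime divisor of $W$. By Lang's theorem the conic splits over the fraction field of the strict henselization at $\Xi$. So it extends to a $\PP^1$-bundle over an \'etale neighborhood of a general point of $\Xi$.

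Suppose the closure of the branch divisor has multiplicity $\mu>n/2$ along a section over $\Xi$. An elementary transformation there lowers the order of its discriminant by $(n-1)(2\mu-n)$. We may therefore arrange that all multiplicities are at most $n/2$.

Next, repeatedly blow up the codimension two loci over $\Xi$ along which the strict transform of the branch divisor meets the reduced preimage of $\Xi$ with multiplicity at least $2$. This terminates, by embedded resolution of curves. After shrinking, all centers are sections over $\Xi$, and all multiplicities and intersection numbers are constant along them.

\begin{definition}
A \emph{test curve} is a smooth projective curve $B\subset W$ through a general point of $W$ which meets $W\setminus W^\circ$ only transversally, at general points of the divisors $\Xi$.
\end{definition}

Here ``general'' refers to dense open sets fixed in advance.

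\begin{notation}
Restricting to $B$ gives a $\PP^1$-bundle $P\to B$, a reduced branch curve $D\subset P$ of degree $n$ over $B$, and a blow-up $\widetilde P\to P$. The strict transform $R$ of $D$ is smooth and transverse to the reduced fibers. We write $\pi$ for each projection to $B$.

The letter $p$ ranges over the points blown up, including infinitely near ones, and $\mu_p\leq n/2$ is the multiplicity of the strict transform of $D$ at $p$. We call $p$ \emph{free} if it lies on one component of its fiber, and a \emph{satellite} if it lies on two. A point $b\in B$ is \emph{special} if some $p$ lies over it. Let $s$ be the number of special points and $\ram$ the degree of the ramification divisor of $R\to B$. Put
\[
M:=\sum_p\mu_p,\qquad x:=-\tfrac12K_{P/B}\cdot D.
\]
For a set $A$ of components of $D$, define $D_A,R_A,n_A,\mu_p^A,\ram_A,x_A$ in the same way.
\end{notation}

\begin{lemma}\label{l:num}
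For every $A$,
\begin{gather}
\ram_A=\sum_{p\text{ satellite}}\mu_p^A,\qquad R_A^2=\ram_A+2x_A-\sum_p\mu_p^A,\label{e:adj}\\
2(n_A-1)x_A=\ram_A+\sum_p\mu_p^A(\mu_p^A-1).\label{e:disc}
\end{gather}
Moreover $0\leq x\leq \sum_p\mu_p^2/(2n-2)\leq 3M/10$. At most one component $a$ has $x_a<0$, and it satisfies $|x_a|\leq M/n$.
\end{lemma}

\begin{proof}
Let $E_p$ be the total transform of the exceptional curve of $p$. For a fiber $F$ of $\widetilde P$ we have $F_{\mathrm{red}}=F-\sum E_p$, summed over the satellites in $F$. Intersecting with $R_A$ gives the first identity. The second is adjunction. The third follows from $R_A^2=D_A^2-\sum(\mu^A_p)^2$ and $D_A^2=2n_Ax_A$. These imply the bounds on $x$.

If $x_a<0$, then $n_a=1$ by \eqref{e:disc}. For any other component $a'$ we have $0\leq D_a\cdot D_{a'}=x_{a'}+n_{a'}x_a$. Summing gives $x\geq(n-2)|x_a|$.
\end{proof}

We also record collisions using clusters, in the terminology of \cite{DDMM}.

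\begin{definition}
Let $t$ be a parameter at a special point $b$. Choose a fiber coordinate $z$ in which the branch points are Puiseux series $z_1,\dots,z_n$ without poles. A \emph{cluster} is a set $S=\{j:\ord_t(z_j-z_i)\geq\lambda\}$, for some $i$ and some $\lambda>0$, of size $k_S\geq2$. Its \emph{depth} is the largest such $\lambda$. Its \emph{length} $\ell_S$ is its depth minus the depth of the next larger cluster, or simply its depth if $S$ is maximal.
\end{definition}

\begin{lemma}\label{l:discs}
\begin{enumerate}
\item Over each special point, $\sum_S\ell_Sk_S\leq\sum_{p\text{ free}}\mu_p$.
\item Suppose that at a free point the reduced fiber is $t'=0$ and the strict transform of $D$ is $z'^2=t'^j$. Then the corresponding branch points form clusters of size $2$ and of total length at least $j/2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take a point on any of the blow-ups which lies on a single fiber component $E$, of multiplicity $e$. Choose coordinates $t',z'$ there with $t=t'^e$. Pulling back $\frac{dt}{t}\wedge dz$ shows that $\partial z/\partial z'$ is a unit times $t'^\nu$, where $\nu$ is the multiplicity of $E$ in $\sum_{p\text{ free}}E_p$. So the Puiseux series specializing to our point form $e$ disjoint open discs of radius $|t|^{\nu/e}$. On each of them, passing from $z'$ to $z$ adds $\nu/e$ to the order of every difference. This proves (2).

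For (1), apply this at a point of $R$. Each of the $e$ discs contains just one branch point $z_i$, so
\[
\sum_{S\ni i}\ell_S=\max_{j\neq i}\ord_t(z_i-z_j)\leq\nu/e.
\]
Since the branch is transverse to $E$, the integer $\nu$ is the sum of its multiplicities at free points. Now sum over $i$.
\end{proof}

\section{Bounding the degree of the tangent sheaf}\label{s:tangent}

Let $\VV$ be the generic fiber of $\pi_*\OO_R(R)$. This is the $n$-dimensional $\mathbb C(B)$-vector space of first order motions of the branch points. Dividing by the $3$-dimensional subspace coming from $\pi_*T_{P/B}$ gives the tangent space to $[\Hur_{d,g}/\PGL_2]$. Let $\delta$ be the degree of the image of the sheaf $T_W|_B$ in this quotient. If $W\dashrightarrow H_{d,g}$ is generically finite onto its image, then $\delta=-K_W\cdot B$.

\begin{proposition}\label{p:tangent}
If $\eta\leq1/2$, then
\[
-\delta\geq\sum_{p\text{ free}}(\mu_p-1)+\frac{\ram}2-2x-s-O(\eta M).
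\]
\end{proposition}

Consider sections along $P$ of the tangent bundle of the total space of the conic bundle, using the chosen models over the boundary. Keep those which lift a local section of $T_W|_B$ that is tangent to $\Xi$ at the special points. Each such field displaces the branch divisor, and so gives an element of $\VV$. These elements form a coherent sheaf $\Lambda\subset\VV$ on $B$, spanning a subspace $U$ of codimension $c$. Since $\deg\pi_*T_{P/B}=0$,
\begin{equation}\label{e:lambda}
\deg\Lambda\geq\delta-s.
\end{equation}

A few branch points may move much faster than the others, so we cannot simply charge an average cost to each of the $c$ missing directions. We will separate a small set $J$ of fast components from the remaining set $A$, writing $\VV=\VV_A\oplus\VV_J$.

\begin{lemma}\label{l:lift}
For any partition $A\sqcup J$ of the components of $D$:
\begin{enumerate}
\item the projection of $\Lambda$ to $\VV_J$ lies in $\pi_*(T_{P/B}|_{R_J})$;
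\item $\Lambda\cap\VV_A$ has a subsheaf contained in $\pi_*\OO_{R_A}(R_A)$, of colength at most the number of free $p$ with $\mu_p^J=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Both claims are clear away from the special points. Near a special point, each $z_i$ is a holomorphic function of a root of the equation $t$ of $\Xi$ and of coordinates along $\Xi$. Vector fields tangent to $\Xi$ preserve such functions, which gives (1).

For (2), we lift our fields through the blow-ups, keeping them tangent to the components over $\Xi$. At a satellite there is no obstruction. At a free point, choose coordinates $t',z',y_1,y_2,\dots$ in which the component is $t'=0$, the center is $t'=z'=0$, and the surface over $B$ is $y=0$. A field
\[
\xi=a\,t'\partial_{t'}+h\,\partial_{z'}+\sum c_i\partial_{y_i}
\]
along $y=0$ lifts exactly when $h(p)=0$. This condition has colength at most $1$.

If $\mu_p^J>0$ and $\xi$ has zero image in $\VV_J$, the condition holds automatically. Indeed, let $f$ define the branches of the branch divisor through $p$ which belong to $J$. Then $\xi f\in(f)$ on $y=0$. On $t'=0$ the function $f$ is a unit times $z'^k$ with $k\geq1$. Hence $hz'^{k-1}\in(z'^k)$ there, and $h(p)=0$.

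Finally, a field which lifts through all the blow-ups gives a section of the normal bundle $\OO_R(R)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:tangent}]
If $L$ is a line bundle on a component $R_a$, then every subsheaf of $\pi_*L$ has slope at most $\deg L/n_a$. This follows by adjunction, since pullback preserves semistability.

\emph{Choosing $J$.} Put $h_a:=(K_{\widetilde P/B}\cdot R_a)_+/n_a$. As $K_{\widetilde P/B}\cdot R_a=\sum_p\mu_p^a-2x_a$, Lemma~\ref{l:num} gives $\sum n_ah_a\leq 2M$. The dual of $\pi_*\OO_{R_a}(R_a)$ is $\pi_*(K_{\widetilde P/B}|_{R_a})$, so its quotients have slope at least $-h_a$.

Order the components so that $h_a$ increases. Let $c(A)$ be the dimension of the image of $\VV_A$ in $\VV/U$. Choose an initial segment $A$, with complement $J$, minimizing $c(A)+\eta n_J$. Comparing with $J=\emptyset$ shows $n_J\leq\eta n$. Comparing with a shorter initial segment $A'$ shows
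\begin{equation}\label{e:greedy}
c(A)-c(A')\leq\eta(n_A-n_{A'}).
\end{equation}

\emph{The components in $A$.} Let $Q$ be the image of $\pi_*\OO_{R_A}(R_A)$ in $\VV/U$. Filter it by initial segments, and let $c_a$ be the ranks of the graded pieces. Summation by parts and \eqref{e:greedy} give
\[
\deg Q\geq-\sum_{a\in A}c_ah_a\geq-\eta\sum_{a\in A}n_ah_a\geq-2\eta M.
\]
The bundle $\pi_*\OO_{R_A}(R_A)$ has degree $R_A^2-\ram_A/2$. By Lemma~\ref{l:lift}(2),
\[
\deg(\Lambda\cap\VV_A)\leq R_A^2-\tfrac12\ram_A+\#\{p\text{ free}:\mu_p^J=0\}+2\eta M.
\]
By Lemma~\ref{l:lift}(1), the projection of $\Lambda$ to $\VV_J$ has degree at most $\sum_{a\in J}(2x_a)_+\leq2x_J+2M/n$. Adding the two bounds and using \eqref{e:adj}, we obtain
\begin{equation}\label{e:almost}
\deg\Lambda\leq 2x-\frac\ram2-\sum_{p\text{ free}}(\mu_p-1)+\Big[\frac{\ram_J}2+\sum_{p\text{ free}}(\mu_p^J-1)_+\Big]+O(\eta M).
\end{equation}

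\emph{The components in $J$.} Put $\lambda:=n_J/n_A\leq2\eta$. The class $D_J-\lambda D_A$ is a multiple of a fiber, and $R_J\cdot R_A=0$. Hence
\[
R_J^2+\lambda^2R_A^2=-\sum_p(\mu_p^J-\lambda\mu_p^A)^2.
\]
By Lemma~\ref{l:num}, this becomes
\[
\ram_J+\sum_p\big((\mu_p^J-\lambda\mu_p^A)^2-\mu_p^J\big)=-2x_J-\lambda^2R_A^2\leq O(\eta M).
\]
For an integer $\mu\geq0$ and a real $y\geq0$ we have $(\mu-y)^2-\mu\geq(\mu-1)_+-2y$; when $\mu\geq1$ the difference is $(\mu-y-1)^2$. So the bracket in \eqref{e:almost} is $O(\eta M)$, and \eqref{e:lambda} finishes the proof.
\end{proof}

\section{A Bogomolov inequality for resolvent bundles}\label{s:bog}

Let $\rho$ be an irreducible representation of $S_d$ of dimension $r>1$, and put $\chi:=\frac1r\operatorname{tr}\rho$. Writing $\tau$ for a transposition, define
\[
u:=1-\chi(\tau)^2,\qquad \alpha:=\frac{\chi((123))-\chi(\tau)^2}{u},\qquad \beta:=\frac{\chi((12)(34))-\chi(\tau)^2}{u}.
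\]
Thus the pairing $\frac1u\chi\big((\tau-\chi(\tau))(\tau'-\chi(\tau))\big)$ equals $1$, $\alpha$ or $\beta$, according as the transpositions $\tau,\tau'$ are equal, overlapping or disjoint.

\begin{definition}\label{d:weight}
Let $S$ be a cluster. In a nearby fiber, take a small disc containing just the points of $S$. Standard loops in it have monodromies $\tau_i$, $i\in S$, which generate a product of symmetric groups $G_S$. Let $\bar\tau_i$ be the average of the $G_S$-conjugates of $\tau_i$ in the group algebra.

Call $S$ \emph{cubic} if it is maximal, contains no smaller cluster, and has $G_S=S_3$ and $k_S\leq3$. The \emph{weight} of $S$ is $w_S:=0$ if $k_S\geq5$, and otherwise
\[
w_S:=\frac1u\,\chi\Big(\big(\textstyle\sum_{i\in S}(\bar\tau_i-\chi(\tau))\big)^2\Big)+\begin{cases}\frac2{27}k_S^2(1-\alpha)&\text{if $S$ is cubic,}\\0&\text{if not.}\end{cases}
\]
\end{definition}

\begin{proposition}\label{p:bog}
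Summing over the clusters at all special points,
\[
\sum_S\ell_Sw_S\leq\sum_{p\text{ free}}\mu_p-2x+O(\eta^2M).
\]
\end{proposition}

\subsection{Bounding the splitting type}
For a cover with Galois closure $f:C\to\PP^1$, let $E_\rho:=(f_*\OO_C\otimes\rho)^{S_d}$. It has a logarithmic connection $\nabla$ with monodromy $\rho$.

\begin{lemma}\label{l:gaps}
At a general point of a family of codimension $c$, consecutive degrees in the splitting of $E_\rho$ differ by at most $c+1$.
\end{lemma}

\begin{proof}
Work near a general point of $W\times\PGL_2$, where the splitting type is constant. The velocities $(v_i)$ of the branch points $z_i\in\mathbb A^1$ fill a subspace of $\mathbb C^n$ of codimension $c$. Suppose there is a gap of size $m\geq2$. Let $F$ be the subbundle formed by the summands above the gap, and $Q$ the quotient. Then $\nabla$ induces a logarithmic $1$-form $\Theta$ on the total space with values in $\operatorname{Hom}(F,Q)$.

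Since $\rho$ is irreducible, $\Theta$ is nonzero on our fiber $\PP^1$. As $\operatorname{Hom}(Q,F)(-m)$ is globally generated, it has a section $\phi$ for which $\operatorname{tr}(\phi\Theta)$ is a nonzero section of $\Omega_{\PP^1}(\sum z_i)(-m)$. For degree reasons, at least $m+2$ of its residues $e_i$ are nonzero.

The polar part of $\Theta$ at $z_i$ is a multiple of $d\log(z-z_i)$. So contracting $\operatorname{tr}(\phi\Theta)$ with a tangent vector to the base gives a section of $\OO(-m)$ with polar parts $-v_ie_i/(z-z_i)$. Multiplying by $z^jdz$ and applying the residue theorem gives
\[
\sum_iv_ie_iz_i^j=0\qquad(0\leq j\leq m-2).
\]
These $m-1$ conditions on $(v_i)$ are independent, by Vandermonde. Hence $m-1\leq c$.
\end{proof}

\subsection{Extending the bundle over the special fibers}
Choose a finite cover $B'\to B$ over which the branch points are sections, with sufficiently divisible ramification indices over the special points. We divide all intersection numbers by the degree over $P$.

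Let $Y$ be the normalized blow-up of $P\times_BB'$ along all the ideals
\[
I_S=(z-z_i,\ t^{\operatorname{depth}S}),\qquad i\in S.
\]
Let $V_S$ be the divisor of $I_S$ minus that of the next larger cluster, if there is one. It is effective. The strict transform $\sigma_i$ of the $i$th section is its pullback minus $\sum_{S\ni i}V_S$, and the $\sigma_i$ are disjoint. The divisors of $I_S$ and $I_{S'}$ have intersection number equal to minus the depth of the smallest cluster containing $S\cup S'$, or $0$ if there is none. Therefore distinct $V_S$ are orthogonal, and
\[
V_S^2=-\ell_S,\qquad V_S\cdot\sigma_i=\begin{cases}\ell_S&i\in S,\\0&i\notin S.\end{cases}
\]
With $\Sigma:=\sum\sigma_i$, Lemmas~\ref{l:num} and \ref{l:discs} give
\begin{equation}\label{e:sigma}
\Sigma^2=2x-\sum_S\ell_Sk_S,\qquad\sum_i|\sigma_i^2|\leq2M.
\end{equation}

By Abhyankar's lemma, the Galois cover of $Y$ is unramified along the fiber components. Choose a smooth projective surface $X$, generically finite over this cover, on which the finitely many rational multiples of the $V_S$ used below are integral divisors. Such an $X$ is obtained from Bloch--Gieseker and cyclic coverings \cite[\S4.1]{Laz}. For a torsion-free sheaf $\mathscr G$ on $X$, put
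\[
\var(\mathscr G):=\frac{2\operatorname{ch}_2(\mathscr G)}{\rk\mathscr G}-\Big(\frac{c_1(\mathscr G)}{\rk\mathscr G}\Big)^2.
\]

\begin{lemma}\label{l:extend}
There is a vector bundle $\EE$ on $X$ which equals the pullback of $E_\rho$ on the generic fiber and satisfies
\begin{gather}
\rho\otimes\OO_X\Big(-\tfrac12\Sigma-2\sum_{k_S\leq4}V_S\Big)\subset\EE\subset\rho\otimes\OO_X,\label{e:sandwich}\\
\var(\EE)=\frac u{16}\Big(\Sigma^2+\sum_S\ell_Sw_S\Big).\label{e:var}
\end{gather}
\end{lemma}

\begin{proof}
On the Galois cover, $\Sigma/2$ is a disjoint union of curves, each fixed by a transposition $\tau$. Take the sections of $\rho\otimes\OO$ whose values along each curve lie in the corresponding $\rho^\tau$, and let $\EE_0$ be the pullback of this bundle to $X$. It has the right generic fiber, and $\var(\EE_0)=\frac u{16}\Sigma^2$.

We modify $\EE_0$ once for each $S$ with $k_S\leq4$, treating larger clusters first. Near the support of $V_S$, the Galois cover is induced from a $G_S$-cover. So near each connected component of the preimage of $V_S$, the bundle is a direct sum according to the isotypic decomposition of $\rho$ under the corresponding conjugate of $G_S$. A summand $\mathscr G$ satisfies
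\[
c_1(\mathscr G)\cdot V_S=e\,\ell_S\rk\mathscr G,
\]
where the \emph{slope} $e\in[-2,0]$ is the scalar by which $-\frac14\sum_{i\in S}(1-\bar\tau_i)$ acts. Earlier modifications respect this decomposition. They do not change $e$, because near $V_S$ the divisor of a larger cluster is a multiple of the fiber.

Replace each $\mathscr G$ by $\mathscr G(eV_S)$. This adds $e^2\ell_S\rk\mathscr G$ to $2\operatorname{ch}_2$ for each summand. It adds $\bar e^2\ell_S$ to $(c_1/r)^2$, where $\bar e$ is the mean slope. So $\var$ increases by $\ell_S$ times the variance of the slopes. This accounts for the first term in Definition~\ref{d:weight}.

When $S$ is cubic we refine this step. Write $k=k_S$ and $\ell=\ell_S$. Near the corresponding point of $P\times_BB'$ we have a normal, hence flat, triple cover. Its discriminant vanishes to order $k\leq3$ on the fiber. A cubic algebra which is not monogenic has discriminant in the fourth power of the maximal ideal. So the cover is $y^3+a_2y+a_3=0$, where $a_2,a_3$ vanish at the point. After changing $z$, we have $a_3=z$ if $k=2$. If $k=3$, we have $a_2=z$, and $a_3$ vanishes to order at least $2$ on the fiber.

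The $k$ roots of $4a_2^3+27a_3^2$ are pairwise at distance $|t|^\ell$. The Newton polygon then shows that $\ord_t a_2(0,t)=2\ell/3$ when $k=2$. When $k=3$, it shows that $\ord_ta_3(0,t)=3\ell/2$ and $\ord_t\partial_za_3(0,t)\geq\ell/2$. In both cases, $(a_2^3,a_3^2)$ and $I_S^k$ have the same integral closure.

Hence the section $(y_1,y_2,y_3)$ of the standard representation of $S_3$ vanishes exactly on $\frac k6V_S$. In each standard summand $\mathscr G$, which has slope $-k/4$, it spans a line subbundle $\mathscr L$ of slope $-k/6$, with quotient of slope $-k/3$. We replace $\mathscr G$ by
\[
\mathscr L(-\tfrac k6V_S)+\mathscr G(-\tfrac k3V_S).
\]
This again twists each graded piece by its own slope. Standard summands make up a proportion $\frac23u(1-\alpha)$ of $\rho$, so the variance of the slopes grows by a further
\[
\tfrac23u(1-\alpha)\big(\tfrac k{12}\big)^2=\tfrac u{16}\cdot\tfrac2{27}k^2(1-\alpha).\qedhere
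\]
\end{proof}

\subsection{Completing the proof}

\begin{proof}[Proof of Proposition~\ref{p:bog}]
Let $a_1>a_2>\cdots$ be the degrees occurring in $E_\rho$, with multiplicities $r_j$ and mean $\bar a$. By Lemma~\ref{l:gaps} they lie in an interval of length $O(c+1)$. Extend the Harder--Narasimhan filtration of the generic fiber to saturated subsheaves $\mathscr F_j\subset\EE$, with graded pieces $\mathscr G_j$. Let $F$ be the class of a fiber.

Bogomolov's theorem \cite[Theorem 7.3.3]{HL} says that a sheaf with $\var>0$ has a subsheaf for which the difference of the classes $c_1/\rk$ lies in the open positive cone. Such a class is positive on $F$. Since $\mathscr G_j$ is semistable on the generic fiber, it follows that $\var(\mathscr G_j)\leq0$. Therefore
\[
\var(\EE)\leq\sum_j\frac{r_j}r\zeta_j^2,\qquad\text{where }\zeta_j:=\frac{c_1(\mathscr G_j)}{r_j}-\frac{c_1(\EE)}r.
\]
The class $\zeta_j-(a_j-\bar a)\Sigma/n$ is orthogonal to $F$, so its square is at most $0$ by the Hodge index theorem. Using \eqref{e:sigma} and summing by parts,
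\begin{equation}\label{e:hodge}
\var(\EE)\leq\frac2{rn}\sum_j(a_j-a_{j+1})\Big(c_1(\mathscr F_j)-\frac{\rk\mathscr F_j}rc_1(\EE)\Big)\cdot\Sigma+O(\eta^4M).
\end{equation}

Let $\mathscr F_j'$ be the saturation of $\mathscr F_j$ in $\rho\otimes\OO_X$. Then $-c_1(\mathscr F_j')$ has at most finitely many base points, so it is nef. By \eqref{e:sandwich}, both $c_1(\mathscr F_j')-c_1(\mathscr F_j)$ and $-c_1(\EE)$ are represented by effective divisors bounded by $r(\frac12\Sigma+2\sum_{k_S\leq4}V_S)$. Pushing forward to $Y$ and using \eqref{e:sigma}, any such divisor has intersection number $O(M)$ with $\Sigma$. So each intersection number in \eqref{e:hodge} is bounded above by $O(M)$, and $\var(\EE)\leq O(\eta^2M)$. Now apply \eqref{e:var}, \eqref{e:sigma} and Lemma~\ref{l:discs}(1).
\end{proof}

\section{Computing the local contributions}\label{s:local}

\subsection{Choosing the representations}
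The weights are affine functions of $(\alpha,\beta)$, so Proposition~\ref{p:bog} also holds for convex combinations of representations.

\begin{lemma}\label{l:reps}
There is a convex combination of irreducible representations, involving the standard one with positive coefficient, such that $(\alpha,\beta)=(-\frac18,0)$ if $d=6$, while $\alpha>-\frac18$ and $\beta>0$ if $d\geq7$.
\end{lemma}

\begin{proof}
The sum of all transpositions acts by a scalar, which gives
\[
1+2(d-2)\alpha+\tbinom{d-2}2\beta=0.
\]
So it suffices to achieve $\alpha=-\frac18$ for $d=6$, and $\alpha=-\frac1{2d-5}$ for $d\geq7$. The standard representation has $\alpha=\frac{d-5}{4(d-2)}>0$.

Now take the partition $(\lceil d/2\rceil,\lfloor d/2\rfloor)$. Its restriction to $S_3$ does not contain the sign character, so $1-3\chi(\tau)+2\chi((123))=0$. Hence $1-\alpha=3/(2+2\chi(\tau))$. The content formula gives $\chi(\tau)=\frac{d-4}{2d-2}$ for even $d$ and $\chi(\tau)=\frac{d-3}{2d}$ for odd $d$. So $\alpha=-\frac1{d-2}$ and $\alpha=-\frac1{d-1}$ respectively. In both cases this is less than the required value.
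\end{proof}

We use this combination from now on. Definition~\ref{d:weight} gives the following weights.
\[
\renewcommand{\arraystretch}{1.2}
\begin{array}{c|c|c|c}
k_S&G_S&w_S&\text{value at }(-\frac18,0)\\\hline
2&S_2&4&4\\
2&S_2^2&2+2\beta&2\\
2&S_3\text{, not cubic}&\frac43(1+2\alpha)&1\\
2&S_3\text{, cubic}&\frac4{27}(11+16\alpha)&4/3\\\hline
3&S_2&9&9\\
3&S_2^2&5+4\beta&5\\
3&S_2^3&3+6\beta&3\\
3&S_3\text{, not cubic}&3+6\alpha&9/4\\
3&S_3\text{, cubic}&\frac13(11+16\alpha)&3\\
3&S_3\times S_2&\frac13(7+8\alpha)+4\beta&2\\
3&S_4&\frac32(1+4\alpha+\beta)&3/4
\end{array}
\]
When $k_S=4$ we only need $w_S>0$. This holds because $G_S$ is then intransitive, so the standard representation has both a zero and a nonzero slope.

\subsection{The local inequality}
Put $\omega(\mu):=\mu/2$ for $\mu<20$ and $\omega(\mu):=\mu/5$ for $\mu\geq20$. For a special point $b$, summing over points and clusters over $b$, define
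\[
M_b:=\sum_p\mu_p,\qquad\varphi_b:=\sum_p\omega(\mu_p)-\#\{p\text{ free}\}+\frac12\sum_S\ell_Sw_S.
\]
Call $b$ \emph{nodal} if it has just one cluster, with $k_S=2$, $G_S=S_2$ and $\ell_S=\frac12$. In that case the covering curve acquires a single node, $M_b=2$ and $\varphi_b=1$.

\begin{proposition}\label{p:local}
Every special point has $\varphi_b\geq1$. If $d\geq7$, there is $\theta>0$ depending only on $d$ such that $\varphi_b\geq1+\theta M_b$ whenever $b$ is not nodal.
\end{proposition}

\begin{proof}[Proof assuming Lemmas~\ref{l:coarse} and \ref{l:sharp}]
By Lemma~\ref{l:coarse}, the claim holds when $M_b$ is large. When $M_b$ is bounded, so are the sizes of the clusters, their lengths, and the denominators of their lengths. Then $\varphi_b$ takes only finitely many values, and Lemma~\ref{l:sharp} applies.
\end{proof}

A free point with $\mu_p=1$ is a tangency of a smooth branch with a fiber component. It is therefore immediately followed by a satellite of multiplicity $1$, and we \emph{pair} these two points. Pairs and free double points contribute $0$ to $\varphi_b$. Every other point contributes at least $\mu_p/7$.

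\begin{lemma}\label{l:coarse}
We have $M_b=O(\varphi_b)$.
\end{lemma}

\begin{proof}
We must count the free points $p$ with $\mu_p\leq2$. Let $E$ be the fiber component through $p$, and $k$ its intersection number at $p$ with the strict transform of $D$.

If $k\geq3$, some unpaired satellite infinitely near $p$ lies on the strict transform of $E$. Each satellite arises in this way at most twice.

If $k=2$, we may assume $p$ is not infinitely near another free point with $k=2$. The germ is $z'^2=t'^j$, and its resolution has $\lceil j/2\rceil$ free points. Clusters of size $2$ have weight at least $1$, so by Lemma~\ref{l:discs}(2) the corresponding clusters contribute at least $j/4$.
\end{proof}

\begin{lemma}\label{l:sharp}
We have $\varphi_b\geq1$. The inequality is strict if $d\geq7$ and $b$ is not nodal.
\end{lemma}

\begin{proof}
A point with $\mu_p\geq20$ contributes at least $3$, so assume there is none. Write $\varphi_b$ as a sum of contributions $\varphi(S)$, one for each maximal cluster $S$, that is, for each point blown up on the fiber $F$ of $P$. The points over it which lie on strict transforms of $F$ have total multiplicity $k_S$, and only the first of them is free. The other points contribute a nonnegative amount. Hence
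\begin{equation}\label{e:phi}
\varphi(S)\geq\tfrac12(k_S-2)+\tfrac12\ell_Sw_S>0.
\end{equation}

\emph{Step 1: most clusters suffice on their own.} If $k_S\geq4$, then \eqref{e:phi} exceeds $1$. If $k_S=2$, then $\ell_S\in\frac12\mathbb Z$. If $k_S=3$, then $\ell_S\geq\frac12$ or $\ell_S=\frac13$. In the latter case the three points are cyclically permuted by the monodromy around $b$, so $S$ contains no smaller cluster and $G_S\neq S_3\times S_2$.

The table now gives $\varphi(S)\geq1$, except for the following \emph{short} clusters:
\begin{enumerate}
\item[(a)] $k_S=2$, $G_S=S_3$, $\ell_S<\frac32$, where $\varphi(S)\geq\frac13$;
\item[(b)] $k_S=2$, $G_S=S_2^2$, $\ell_S=\frac12$, where $\varphi(S)\geq\frac12$;
\item[(c)] $k_S=3$, $G_S=S_4$, $\ell_S<\frac43$, where $\varphi(S)\geq\frac12$.
\end{enumerate}
When $d\geq7$, a maximal cluster which is not short has $\varphi(S)>1$, unless $k_S=2$, $G_S=S_2$ and $\ell_S=\frac12$. So we may assume that all maximal clusters are short.

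\emph{Step 2: short clusters force the cover to branch along $F$.} Choose standard loops in a nearby fiber, adapted to the maximal clusters. Let $\gamma\in S_d$ be the monodromy around $F$. It commutes with each $\tau_i$ lying in no cluster. On the $\tau_i$ in a maximal cluster, conjugation by $\gamma$ acts through the local braid. In particular $\gamma$ normalizes $G_S$ and commutes with the product of these $\tau_i$.

We claim that the sheets moved by $G_S$ lie in $\gamma$-orbits of one common length, which is at least $2$. In case (b) this holds because $\gamma$ exchanges the two transpositions. In cases (a) and (c), the product of the $\tau_i$ is a $j$-cycle with $j=k_S+1$, and $\gamma$ acts on its support as a power of it.

Suppose that power is trivial. Then the local degree $j$ cover is unramified along $F$. Its restriction to $F$ has one branch and a discriminant of order $j-1$, so it is smooth. The cover therefore has the form
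\[
z=y^j+a_{j-2}(t)y^{j-2}+\dots+a_0(t),\qquad a_i\in t\,\mathbb C\{t\}.
\]
The critical points have order at least $1/(j-1)$, so the critical values agree with $a_0$ to order at least $j/(j-1)$. This contradicts shortness, and proves the claim.

\emph{Step 3: there are several short clusters.} Every $\tau_i$ now joins two sheets whose $\gamma$-orbits have the same length. The cover is connected, so all orbits have one length $e\geq2$.

If every branch point lies in a cluster, there are at least $n/3>3$ maximal clusters, and $\varphi_b>1$. Otherwise some transposition commutes with $\gamma$, which forces $e=2$. Then case (a) does not occur, and transpositions outside the clusters preserve each of the $d/2$ orbits. A cluster of type (b) or (c) links only two orbits. By connectedness there are at least $d/2-1$ maximal clusters, so $\varphi_b\geq(d-2)/4$. This is at least $1$, and exceeds $1$ when $d\geq7$.
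\end{proof}

\section{Proving the main results}\label{s:main}

\begin{theorem}\label{t:main}
There are constants $C_d$ and $\theta_d$, with $\theta_6=0$ and $\theta_d>0$ for $d\geq7$, such that every test curve in a family with $\eta\leq1/2$ satisfies
\[
-\delta\geq(\theta_d-C_d\eta)M.
\]
\end{theorem}

\begin{proof}
Add half of Proposition~\ref{p:bog} to Proposition~\ref{p:tangent}. Using \eqref{e:adj}, we get
\[
-\delta\geq\frac12\sum_p\mu_p-\#\{p\text{ free}\}+\frac12\sum_S\ell_Sw_S-x-s-O(\eta M).
\]
By Lemma~\ref{l:num}, $x\leq\frac3{10}\sum_{\mu_p\geq20}\mu_p+O(M/n)$. Therefore
\[
-\delta\geq\sum_{b\text{ special}}(\varphi_b-1)-O(\eta M).
\]
For $d=6$, Proposition~\ref{p:local} finishes the proof.

For $d\geq7$, let $N_1$ be the number of nodal points and put $M':=M-2N_1$. Proposition~\ref{p:local} gives $-\delta\geq\theta M'-O(\eta M)$. A nodal point contributes $2$ to the left side of Proposition~\ref{p:bog} and $1$ to the sum on the right. Hence $N_1\leq M'+O(\eta M)$, and so $M\leq3M'+O(\eta M)$. We may take $\theta_d=\theta/3$.
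\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:A}]
Choose $0<\varepsilon_d\leq1/4$ with $C_d\sqrt{\varepsilon_d}\leq\theta_d/2$. Consider a subvariety of codimension at most $\varepsilon_dn-1$. Branch divisors with a nontrivial symmetry depend on at most $n/2-1$ moduli, so its general member has no automorphisms. Thus any smooth projective model $Z$ of it is a family.

Choose $Z$ so that the branch divisor defines a morphism to the invariant theory quotient of $\PP^n$ by $\mathrm{SL}_2$. This morphism is generically finite onto its image. Let $L$ be the pullback of the hyperplane class given by the invariants of a sufficiently divisible degree $e$. It is nef and big. On a test curve, these invariants are sections of a line bundle of degree $ex$, so $L\cdot B\leq ex\leq eM$. Theorem~\ref{t:main} therefore gives $\kappa>0$ such that
\begin{equation}\label{e:final}
-\delta\geq\kappa\,L\cdot B
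\end{equation}
for every test curve in every smooth variety $W$ with a dominant morphism to $Z$.

Suppose $Z$ is uniruled. Take $W=\PP^1\times T$ dominating $Z$, with a general fiber $B\cong\PP^1$ mapping nonconstantly. Then $T_W|_B$ is globally generated, so $\delta\geq0$, while $L\cdot B>0$. This contradicts \eqref{e:final}. Hence $Z$ is not uniruled, and $K_Z$ is pseudo-effective by \cite{BDPP}.

Let $A$ be a smooth very ample divisor and $\lambda\in(0,1)$ a rational number. The pair $(Z,\lambda A)$ is klt and $K_Z+\lambda A$ is big. By \cite{BCHM}, there is a birational map from $Z$ to a normal projective variety $Z'$, whose inverse contracts no divisor, on which $K_Z+\lambda A$ becomes an ample class $A'$ of the same volume.

Some open $W\subset Z$ is isomorphic to an open subset of $Z'$ whose complement has codimension at least $2$. A general complete intersection curve $B$ of multiples of $A'$ is then a test curve in $W$. By \eqref{e:final},
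\[
A'\cdot B\geq K_Z\cdot B\geq\kappa\,L\cdot B.
\]
Put $k:=\dim Z$. The Khovanskii--Teissier inequality \cite[\S1.6]{Laz}, applied on a common resolution, gives
\[
A'^k\geq\kappa\,L\cdot A'^{k-1}\geq\kappa\,(L^k)^{1/k}(A'^k)^{(k-1)/k}.
\]
So $\operatorname{vol}(K_Z+\lambda A)\geq\kappa^kL^k$ for all $\lambda$. Letting $\lambda\to0$ shows that $K_Z$ is big.

For the last assertion, the image in $H_{d,g}$ of a unirational subvariety of $\Hur_{d,g}$ is unirational, and its codimension is no larger.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:B}]
Take $W=\PP^N$ and let $B$ be a general line. The image in $\Hur_{6,g}$ has dimension at most $n-c=(1-\eta^2)n+1$. So it suffices to bound $\eta m$ from below, and we may assume $\eta\leq1/2$.

Since $T_W(-1)$ is globally generated, $\delta\geq n-3-c\geq n/2$. We construct the local models from the product $\PP^1\times W$ by elementary transformations. These only lower the degree $2(n-1)x$ of the discriminant on $B$, so $x\leq m$. At most $2\ram$ points have $\mu_p=1$, because the free ones are paired with satellites. By \eqref{e:disc},
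\[
M\leq\sum_p\mu_p(\mu_p-1)+2\ram\leq4(n-1)x\leq4nm.
\]
Theorem~\ref{t:main} now gives $n/2\leq4C_6\,\eta\,nm$, that is, $\eta m\geq1/(8C_6)$.
\end{proof}

\end{document}
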